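\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\nc}{\newcommand}\nc{\on}{\operatorname}
\nc{\kk}{{\mathbf k}}\nc{\QQ}{{\mathbb Q}}
\nc{\A}{{\mathfrak a}}\nc{\D}{{\mathfrak d}}\nc{\E}{{\mathfrak e}}
\nc{\G}{{\mathfrak g}}\nc{\fl}{{\mathfrak l}}\nc{\M}{{\mathfrak m}}
\nc{\N}{{\mathfrak n}}\nc{\fp}{{\mathfrak p}}\nc{\fq}{{\mathfrak q}}
\nc{\fs}{{\mathfrak s}}\nc{\U}{{\mathfrak u}}\nc{\Z}{{\mathfrak z}}
\nc{\GL}{{\mathfrak{gl}}}\nc{\SL}{{\mathfrak{sl}}}\nc{\grt}{{\mathfrak{grt}}}
\nc{\cD}{{\mathcal D}}\nc{\cF}{{\mathcal F}}\nc{\cG}{{\mathcal G}}
\nc{\cH}{{\mathcal H}}\nc{\cQ}{{\mathcal Q}}
\nc{\LBA}{{\on{LBA}}}\nc{\QLBA}{{\on{QLBA}}}
\nc{\dGC}{{\on{dGC}}}\nc{\oGC}{{\on{oGC}}}
\nc{\ad}{\on{ad}}\nc{\Ad}{\on{Ad}}\nc{\id}{\on{id}}\nc{\Rel}{\on{Rel}}
\nc{\la}{\langle}\nc{\ra}{\rangle}

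\begin{document}

\title{Uniqueness of quantizations of quasi-Lie bialgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the quantization of a quasi-Lie bialgebra depends on the
quantization functor. In finite dimension, all functors give twist equivalent
results, and isomorphic Hopf algebras in the case of a Lie bialgebra. In particular,
the Etingof--Kazhdan quantization of a finite dimensional Lie bialgebra is
independent of the associator. On the other hand, a single Lie bialgebra of countable
dimension separates all classes of quantization functors. We also prove that the
Etingof--Kazhdan construction itself is a bijection from associators to these
classes. The first result rests on the structure of Manin pairs, which forces a graph
cohomology class to vanish. The others rest on an invariant attached to the quadratic
relations of a graded Hopf algebra.
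\end{abstract}

\maketitle

Throughout, the ground field $\kk$ has characteristic zero. An associator is a
group-like Drinfeld associator over $\kk$, with braiding $e^{t/2}$.

\section{Introduction and main results}

Etingof and Kazhdan attach to each associator $\Phi$ a quantization functor $Q_\Phi$
of Lie bialgebras (\cite{EK1,EK2}). The main theorem of Enriquez and Halbout in
\cite{EH} says that every quantization functor of Lie bialgebras extends to quasi-Lie
bialgebras, uniquely up to equivalence and twist. There are therefore maps
\begin{equation}\label{maps}
\{\text{associators}\}\longrightarrow
\frac{\{\text{functors for Lie bialgebras}\}}{\text{equivalence}}
\stackrel{\sim}{\longleftarrow}
\frac{\{\text{functors for quasi-Lie bialgebras}\}}{\text{equivalence, twist}}.
\end{equation}
This compares the functors with one another. We compare their values $Q(\G)$ on a
given (quasi)Lie bialgebra $\G$. Isomorphisms and twist equivalences of quantizations
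of $\G$ are always required to be trivial modulo $\hbar$. Our main results are the
following.

\begin{thm}\label{thm:finite}
Let $\G$ be a finite dimensional quasi-Lie bialgebra over $\kk$.

1) For any two quantization functors $Q,Q'$ of quasi-Lie bialgebras, $Q(\G)$ and
$Q'(\G)$ are twist equivalent.

2) If $\G$ is a Lie bialgebra, then for any two quantization functors $Q,Q'$ of Lie
bialgebras, the Hopf algebras $Q(\G)$ and $Q'(\G)$ are isomorphic. In particular,
$Q_\Phi(\G)$ is independent of $\Phi$ up to isomorphism.
\end{thm}

\begin{thm}\label{thm:class}
1) The map $\Phi\mapsto Q_\Phi$ in (\ref{maps}) is bijective. So up to equivalence and
twist, each quantization functor of quasi-Lie bialgebras is the extension of $Q_\Phi$
for exactly one $\Phi$.

2) Let $Q,Q'$ be quantization functors of (quasi)Lie bialgebras with distinct classes
in (\ref{maps}). There is a Lie bialgebra $\G$, defined over $\QQ$ and finitely
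presented as a Lie algebra, such that $Q(\G)$ and $Q'(\G)$ are not twist equivalent.

3) There is a Lie bialgebra $\G_\infty$ of countable dimension such that the twist
equivalence class of $Q(\G_\infty)$ determines the class of $Q$.
\end{thm}

Thus Theorem \ref{thm:finite} fails for every pair of inequivalent functors as soon as
``finite dimensional'' is weakened to ``finitely presented''.

We now describe the closest earlier work. Independence of the associator was known
for particular classes, such as Kac--Moody and nondegenerate triangular Lie bialgebras
(see \cite{EK6} and the discussion in \cite{En}). Up to twist, it was known for the
quasi-Hopf algebra attached to a Lie algebra with an invariant symmetric tensor
(\cite{Dr:Gal}). A direct quantization of quasi-Lie bialgebras, starting from an
associator, is given in \cite{SS}. Using \cite{W1,W2,MW1}, Merkulov and Willwacher
showed in \cite{MW2} that homotopy classes of universal quantizations of Lie
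bialgebras form a torsor under the Grothendieck--Teichm\"uller group. This set can
therefore be identified with the set of associators. Their action is defined by graph
cocycles, and to our knowledge it was not known that $\Phi\mapsto Q_\Phi$ provides such
an identification. This is what Theorem \ref{thm:class}, 1) adds. Their computation of
cohomology is an essential input for both of our theorems.

Here is the idea of the proof of Theorem \ref{thm:finite}. Two quantization functors
differ by the flows of cocycles $\gamma$ made of graphs without directed cycles. In
finite dimension, graphs with directed cycles can also be evaluated (cf.\ \cite{Mo}),
and $\gamma$ becomes a coboundary $d\beta$. This shows that the double $\D$ of $\G$ does
not move, but the subalgebra $\G\subset\D$ might. Its displacement is a class in
$H^2(\G,\kk)$. No formal argument of the same kind removes this class: for Lie
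bialgebras up to homotopy, the Grothendieck--Teichm\"uller action survives when
directed cycles are allowed (\cite{Fr}). We prove that the class vanishes by using the
structure of the Manin pair $(\D,\G)$, described in Section \ref{sec:manin}. A
filtration eliminates the graphs involving the non-semisimple part of $\D$, and a weight
argument eliminates the others (Section \ref{sec:vanishing}).

For Theorem \ref{thm:class}, we use Lie bialgebras $\GL_N\ltimes\U$, where $\U$ is given
by a module of generators $V$ and quadratic relations $W\subset\wedge^2V$. We show that
the quantization remembers $W$, and that changing the associator moves $W$ by an
invariant twist (Section \ref{sec:comparison}). If no $W$ moves, the symbol of this
twist Poisson commutes with all invariants of pairs of matrices. For large $N$, this
forces the associators to agree (Appendix \ref{app}). The argument works at each order
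in $\hbar$, so surjectivity of $\Phi\mapsto Q_\Phi$ follows by counting dimensions.

The isomorphisms of Theorem \ref{thm:finite} are not claimed to be functorial in $\G$.
We also make no claim for superalgebras, or for structures defined over a ring other
than a field.

\section{Quantization functors and graph cocycles}\label{sec:functors}

We collect here the results from the literature that we use, and reduce the main
theorems to two statements, Theorems \ref{thm:vanishing} and \ref{thm:separation}.

\subsection{Quantization functors}\label{sec:qf}

We follow \cite{EH}. Let $\cD$ be either the prop $\LBA$ of Lie bialgebras, with
generators $\mu,\delta$, or the prop $\QLBA$ of quasi-Lie bialgebras, with generators
$\mu,\delta,\varphi$. It is graded by the {\it degree}, for which each generator counts
$1$, and by the {\it $\delta$-degree}, for which $\mu,\delta,\varphi$ count $0,1,2$.

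A quantization functor $Q$ is a (quasi)bialgebra structure on the symmetric algebra
object $S$ of the degree completion of $\cD$, which is the standard one in degree $0$
and has the generators as its classical limit. An equivalence is an automorphism $i$ of
$S$ equal to the identity in degree $0$; it takes $Q$ to $i*Q$. If $\G$ is a (quasi)Lie
bialgebra, evaluating $Q$ at $(\mu_\G,\hbar\delta_\G,\hbar^2\varphi_\G)$ gives a
(quasi)bialgebra $Q(\G)=S(\G)[[\hbar]]$, whose reduction modulo $\hbar$ is canonically
$U(\G)$. The same makes sense for a $\kk[[\hbar]]$-linear structure on $\G[[\hbar]]$.

The twist of a quasi-bialgebra $(A,\Delta,\Phi)$ by $T\in A^{\otimes2}$ has coproduct
$T\Delta T^{-1}$ and associator $T^{2,3}T^{1,23}\Phi(T^{1,2}T^{12,3})^{-1}$. A {\it twist
equivalence} from $A$ to $A'$ is a pair $(i,T)$, where $i$ is an isomorphism from $A$ to
the twist of $A'$ by $T$. By \cite[Proposition 5.1]{EH}, a quantization functor takes
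quasi-Lie bialgebras related by a classical twist to twist equivalent
quasi-bialgebras.

Let $\grt_1[n]$ be the degree $n$ part of the Grothendieck--Teichm\"uller Lie algebra.
It is a space of Lie polynomials in two variables, and is zero for $n\leq2$. Fix an
associator $\Phi$. By \cite{Dr:Gal}, when $\Phi'$ runs over the associators which agree
with $\Phi$ in degrees $<n$, the degree $n$ part $\psi$ of $\Phi'-\Phi$ runs over
$\grt_1[n]$. The structure maps of $Q_\Phi$ are obtained by composing and inverting maps
in which $\Phi$ enters only as $\Phi(\hbar t^{12},\hbar t^{23})$, and the power of
$\hbar$ is the $\delta$-degree. Hence $Q_{\Phi'}-Q_\Phi$ vanishes in $\delta$-degrees
$<n$, and its part of $\delta$-degree $n$ is a linear function of $\psi$.

\subsection{Graph complexes}\label{sec:graphs}

Let $\G$ be a finite dimensional vector space, and equip $\D:=\G\oplus\G^*$ with its
canonical symmetric form $\la\,,\ra$. This form identifies elements of $\wedge(\D)$ with
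alternating forms on $\D$, and extends to a Poisson bracket $\{\,,\}$ of degree $-2$ on
$\wedge(\D)$. A quasi-Lie bialgebra structure on $\G$ is an element
$\Theta=\mu+\delta+\varphi\in\wedge^3(\D)$ such that $\{\Theta,\Theta\}=0$ and
$\Theta|_\G=0$. Then $\Theta(x,y,z)=\la[x,y],z\ra$ defines a Lie bracket on $\D$, for
which $\G$ is a Lagrangian subalgebra (\cite{Dr:QH}). The structure is that of a Lie
bialgebra if also $\Theta|_{\G^*}=0$. Twists are the operators $e^{\{f,-\}}$,
$f\in\wedge^2(\G)$. Applying one is the same as keeping the Manin pair $(\D,\G)$ and
replacing $\G^*$ by another Lagrangian complement of $\G$.

Let $\dGC$ be the complex of connected directed graphs with vertices of valence
$\geq2$, in which a graph with $v$ vertices and $e$ edges has degree $3(v-1)-2e$
(\cite[Section 3]{W2}). The differential preserves the genus $e-v+1$. In genus $n$,
graphs of degree $0$ have $2n+1$ vertices, and graphs of degree $-1$ have $2n$. Graphs
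without directed cycles span a subcomplex $\oGC$.

Let $P:\D\to\G$ be the projection along $\G^*$; its adjoint is $1-P$. Let $B$ be a
commutative dg algebra and let $X\in\wedge(\D)\otimes B$ have total degree $3$. To
evaluate a graph $\Gamma$ on $X$, put $X$ at each vertex. Along each edge, contract a
factor $u$ at the tail with a factor $u'$ at the head to $\la Pu,u'\ra$, in all possible
ways. Then multiply the remaining factors, which we call the {\it free legs}. This is
the standard action of graphs (\cite{W2,Mo}). If $dX+\frac12\{X,X\}=0$, then with the
usual signs and normalizations,
\begin{equation}\label{chain}
(d\Gamma)(X)=d(\Gamma(X))+\{X,\Gamma(X)\}.
\end{equation}

The deformation complex of $\cD$ is $\oplus_{p,q}\cD(\wedge^p,\wedge^q)$, graded by
$p+q-2$; it is the universal version of $(\wedge(\D),\{\Theta,-\})$. We write
$H^1_\cD[\nu]$ for the part of its first cohomology group which has degree $\nu$ in the
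generators. A graph without directed cycles describes a composition in a prop, so it
can be evaluated on the sum of the generators of $\cD$. We use three facts.

\smallskip
(G1) The genus $n$ part of $H^0(\oGC)$ is isomorphic to $\grt_1[n]$
(\cite[Theorem 1.1]{W1}, \cite[Theorem 1]{W2}).

(G2) For $n\geq1$, evaluation maps the genus $n$ part of $H^0(\oGC)$ isomorphically onto
$H^1_\cD[2n+1]$, and $H^1_\cD[2n]=0$.

(G3) $H^0(\dGC)$ vanishes in genus $\geq2$.
\smallskip

For $\cD=\LBA$, (G2) is \cite[Theorem 1.2.1]{MW1}, combined with the Koszulness of the
Lie bialgebra properad (\cite{MV}). Passing from the properad to the prop changes
nothing here: a diagram of $\LBA$ with two or three legs is connected, and if it has
three legs, its degree is odd. For $\cD=\QLBA$, (G2) then follows from the isomorphism
$H^1_\QLBA\simeq H^1_\LBA$ of \cite[Theorem 1.2]{EH}. As for (G3), $\dGC$ is
quasi-isomorphic in genus $\geq2$ to the complex of undirected graphs with vertices of
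valence $\geq3$ (\cite[Proposition 3.4 and Appendix K]{W1}), and such graphs have degree
$\leq-3$.

\subsection{Comparison of two functors}

For $n\geq1$, choose a space $\cH_n$ of cocycles which maps isomorphically onto the
genus $n$ part of $H^0(\oGC)$. Then $\dim\cH_n=\dim\grt_1[n]$, and $\cH_1=\cH_2=0$. An
element $\gamma\in\cH_n$ gives a $1$-cocycle of the deformation complex, that is, a
derivation of $\cD$. This derivation raises the degree by $2n$ and the $\delta$-degree
by $n$. Its exponential $e^\gamma$ is an automorphism of the completed prop, and takes
quantization functors to quantization functors.

\begin{lemma}\label{lemma:torsor}
For any quantization functors $Q,Q'$, there exist $\gamma_n\in\cH_n$ such that $Q'$ and
$\cdots e^{\gamma_2}e^{\gamma_1}Q$ are related by an equivalence (and a twist, if
$\cD=\QLBA$).
\end{lemma}

{\em Proof.} The functors have the same classical limit, so we may assume that they
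agree in degrees $\leq1$. Suppose that they agree in degrees $<\nu$. By the deformation
theory recalled in \cite[Section 2.4]{EH}, antisymmetrizing their difference in degree
$\nu$ gives a class in $H^1_\cD[\nu]$. If this class is zero, they can be made to agree
in degree $\nu$ by an equivalence and a twist which are trivial in degrees $<\nu-1$.
By (G2), the class is zero for $\nu$ even. For $\nu=2n+1$ and $\gamma\in\cH_n$, the
degree $\nu$ part of $e^\gamma Q-Q$ is the image of the degree $1$ part of $Q$ under
$\gamma$, so its class is that of $\gamma$. By (G2) again, we can kill the class by
replacing $Q$ with some $e^{\gamma_n}Q$. The successive corrections converge in the
degree completion. \hfill\qed\medskip

\subsection{Proofs of the main theorems}

The following statements are proved in Sections \ref{sec:vanishing} and
\ref{sec:comparison}.

\begin{thm}\label{thm:vanishing}
Let $\gamma\in\oGC$ be a cocycle of degree $0$ and genus $n\geq2$, and let $\Theta$ be a
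quasi-Lie bialgebra structure on a finite dimensional space $\G$. Then
$\gamma(\Theta)=\{\Theta,b\}$ for some $b\in(\G\otimes\G^*)\oplus\wedge^2(\G)$. If
$\Theta$ is a Lie bialgebra structure, one can take $b\in\G\otimes\G^*$.
\end{thm}

\begin{thm}\label{thm:separation}
There is a countable family $\cF$ of Lie bialgebras, defined over $\QQ$ and finitely
presented as Lie algebras, with the following property. If $n$ is the lowest degree in
which two associators $\Phi,\Phi'$ differ, then for some $\G\in\cF$, the reductions of
$Q_\Phi(\G)$ and $Q_{\Phi'}(\G)$ modulo $\hbar^{n+1}$ are not twist equivalent.
\end{thm}

{\em Proof of Theorem \ref{thm:finite}.} Let $\cG$ be the algebraic group
$\on{GL}(\G)\ltimes\wedge^2(\G)$ in case 1), and $\on{GL}(\G)$ in case 2). It acts on
$\wedge^3(\D)$, and an element $b$ of its Lie algebra acts by $\{b,-\}$. Let $O$ be the
orbit of the structure $\Theta$ of $\G$. It is a smooth locally closed subvariety, and
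the orbit map $\cG\to O$ is smooth.

By Lemma \ref{lemma:torsor}, we may assume that $Q'=\cdots e^{\gamma_4}e^{\gamma_3}Q$.
Then $Q'(\G)$ is the value of $Q$ on a structure
$\tilde\Theta\in\Theta+\hbar\wedge^3(\D)[[\hbar]]$. This structure is obtained from
$\Theta$ by composing the formal flows, at time $\hbar^n$, of the polynomial vector
fields $X\mapsto\gamma_n(X)$. By Theorem \ref{thm:vanishing}, applied over $\bar\kk$,
these vector fields are tangent to $O$ at every point. They therefore preserve the
ideal of its closure, so $\tilde\Theta\in O(\kk[[\hbar]])$. By smoothness,
$\tilde\Theta=g\cdot\Theta$ for some $g\in\cG(\kk[[\hbar]])$ with $g\equiv1$ mod
$\hbar$. In case 2), functoriality gives an isomorphism $Q(\G)\simeq Q'(\G)$. In case
1), $g$ is the product of a linear map and a twist, and we use in addition the
compatibility of $Q$ with twists. \hfill\qed\medskip

{\em Proof of Theorem \ref{thm:class}.} 1) Injectivity follows from Theorem
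\ref{thm:separation}. To prove surjectivity, we work in $\LBA$. Write $Q\equiv_nQ'$ if
the two functors agree in $\delta$-degrees $\leq n$, and $Q\sim_nQ'$ if
$Q\equiv_ni*Q'$ for some equivalence $i$. We prove by induction on $n\geq1$ that for
every associator $\Phi$:

\smallskip
$(A_n)$ if $Q\sim_{n-1}Q_\Phi$, then $Q\sim_nQ_{\Phi'}$ for an associator $\Phi'$ which
agrees with $\Phi$ in degrees $<n$;

$(B_n)$ if $\gamma_j\in\cH_j$ and $\cdots e^{\gamma_2}e^{\gamma_1}Q_\Phi\sim_nQ_\Phi$,
then $\gamma_1=\dots=\gamma_n=0$.
\smallskip

Statement $(B_0)$ is empty. Assume $(B_{n-1})$. Let $\cQ$ be the set of quantization
functors $Q\equiv_{n-1}Q_\Phi$. For $Q\in\cQ$, let $z(Q)$ be the part of $\delta$-degree
$n$ of $Q-Q_\Phi$. It lies in the vector space $Z$ of all collections of structure maps
of $\delta$-degree $n$.

Let $K$ be the group of equivalences $i$ such that $i*Q_\Phi\in\cQ$. The part of
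$\delta$-degree $0$ of such an $i$ is a universal automorphism of the enveloping
algebra of a Lie algebra. It fixes the generators, since the prop of Lie algebras has
no morphism of positive degree with one input. So it is the identity, and
$$
z(i*Q)=z(Q)+z(i*Q_\Phi)\qquad(i\in K,\ Q\in\cQ).
$$
Hence $Z_0:=\{z(i*Q_\Phi)\,|\,i\in K\}$ is a subgroup of $Z$. For $c\in\kk$, we have
$i^c:=\exp(c\log i)\in K$ and $z(i^c*Q_\Phi)=c\,z(i*Q_\Phi)$, because these conditions
are polynomial in $c$ in each degree and hold for integers. So $Z_0$ is a subspace. For
$Q,Q'\in\cQ$, we have $Q\sim_nQ'$ if and only if $z(Q)-z(Q')\in Z_0$.

Define linear maps
$$
\lambda:\cH_n\to Z/Z_0,\quad\gamma\mapsto z(e^\gamma Q_\Phi),\qquad\quad
\lambda':\grt_1[n]\to Z/Z_0,\quad\psi\mapsto z(Q_{\Phi'}),
$$
where $\Phi'=\Phi+\psi+\cdots$ is as in Subsection \ref{sec:qf}. By Lemma
\ref{lemma:torsor} and $(B_{n-1})$, the class of $z(Q)$ lies in the image of $\lambda$
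for each $Q\in\cQ$. In particular, $\on{Im}\lambda'\subset\on{Im}\lambda$. By Theorem
\ref{thm:separation}, $\lambda'$ is injective. The sources of $\lambda$ and $\lambda'$
have the same finite dimension, so $\on{Im}\lambda'=\on{Im}\lambda$ and $\lambda$ is
injective. These two facts give $(A_n)$ and $(B_n)$.

Now let $Q$ be any quantization functor. Lemma \ref{lemma:torsor} gives $Q\sim_0Q_\Phi$
for any $\Phi$. The statements $(A_n)$ produce a convergent sequence of associators,
whose limit $\Phi$ satisfies $Q\sim_nQ_\Phi$ for all $n$. By Lemma \ref{lemma:torsor}
and the statements $(B_n)$, $Q$ is equivalent to $Q_\Phi$.

2) follows from 1), the bijection of \cite{EH} in (\ref{maps}), and Theorem
\ref{thm:separation}.

3) Set $\G_\infty:=\oplus_{\G\in\cF}\G$. For $\G\in\cF$, let $\iota$ and $p$ be the
inclusion and the projection. A twist equivalence $(i,T)$ from $Q(\G_\infty)$ to
$Q'(\G_\infty)$ gives a morphism $Q'(p)\circ i\circ Q(\iota)$ from $Q(\G)$ to the twist of
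$Q'(\G)$ by $Q'(p)^{\otimes2}(T)$. It is the identity modulo $\hbar$, hence an
isomorphism. We conclude as in 2). \hfill\qed\medskip

\section{Structure of Manin pairs}\label{sec:manin}

In this section, $\kk$ is algebraically closed, $\D$ is a finite dimensional Lie algebra
with a nondegenerate invariant symmetric form, and $\G\subset\D$ is a Lagrangian
subalgebra. Lemma \ref{lemma:ideal} is a variant of a result of Kath and Olbrich
(\cite{KO}). Proposition \ref{prop:manin} is modelled on Delorme's description of the
reductive case (\cite{De}).

\subsection{Structure of $\D$}

\begin{lemma}\label{lemma:ideal}
There are an orthogonal decomposition into ideals $\D=\fs\oplus\D'$, with $\fs$
semisimple, and an isotropic ideal $I\subset\D'$, such that $I':=I^\perp\cap\D'$
satisfies $[I',I']\subset I$ and $[I,I']=0$.
\end{lemma}

{\em Proof.} Let $I$ be a maximal isotropic ideal of $\D$. By invariance,
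$[I,I^\perp]=0$. The $\D$-module $I^\perp/I$ has no nonzero isotropic submodule, so all
its submodules are nondegenerate. It is therefore an orthogonal direct sum of simple
submodules. Each of these is a Lie algebra without nontrivial characteristic ideals,
hence abelian or semisimple. Let $\bar\fs$ be the sum of the semisimple ones. Its
preimage in $I^\perp$ is an ideal of $\D$ and a central extension of $\bar\fs$. The
derived algebra $\fs$ of this preimage is thus an ideal of $\D$ which maps isomorphically
onto $\bar\fs$. So $\fs$ is nondegenerate. Set $\D':=\fs^\perp$; then $I'/I$ is the sum of
the abelian summands. \hfill\qed\medskip

\subsection{Structure of $\G$}

For a parabolic subalgebra $\fp\subset\fs$, we write $\fp=\N\oplus\fl\oplus\Z$. Here $\N$
is the nilradical, and $\fl$ and $\Z$ are the derived algebra and the center of a Levi
factor. Let $\N^-$ be the opposite nilradical, and set
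$$
\E:=\N\oplus\fl\oplus\N^-,\qquad\D'':=\Z\oplus\D'.
$$
Then $\D=\E\oplus\D''$ is an orthogonal decomposition, and $\D''$ is a subalgebra in
which $\Z$ is central.

\begin{prop}\label{prop:manin}
One can choose $\fp$ so that $\G=\N\oplus\M\oplus\G''$, where $\M$ is a semisimple
Lagrangian subalgebra of $\fl$ and $\G''$ is a Lagrangian subalgebra of $\D''$.
\end{prop}

{\em Proof.} Let $\fq,\fq'$ be the projections of $\G$ to $\fs,\D'$, and let
$\fq^\perp,\fq'^\perp$ be their orthogonals in $\fs,\D'$. As $\G$ is Lagrangian,
$\fq^\perp=\G\cap\fs$ and $\fq'^\perp=\G\cap\D'$. So $\G$ defines an isomorphism of Lie
algebras $\fq/\fq^\perp\simeq\fq'/\fq'^\perp$, which changes the sign of the form.

Take $\fp$ minimal among the parabolic subalgebras containing $\fq$. Then
$\N=\fp^\perp\subset\fq^\perp$. The image $\M$ of $\fq$ in $\fl$ lies in no proper
parabolic subalgebra of $\fl$. Its algebraic hull therefore has no unipotent radical
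(\cite{BT}). It has no central torus either, since the centralizer of a nontrivial
torus lies in a proper parabolic. So the hull is semisimple; as it has the same derived
algebra as $\M$, it equals $\M$. The derived algebra of $\fq\cap(\fl\oplus\Z)$ is then
$\M$, so $\fq=\N\oplus\M\oplus\Z_0$ for some $\Z_0\subset\Z$. Taking orthogonals in $\fl$
and in $\Z$, we get
$$
\fq^\perp=\N\oplus\M^\perp\oplus\Z_0^\perp,\qquad
\fq/\fq^\perp=(\M/\M^\perp)\oplus(\Z_0/\Z_0^\perp).
$$

The image of $\fq'\cap I'$ in $\fq'/\fq'^\perp$ is a nilpotent ideal. It contains its own
orthogonal, which is the image of $\fq'\cap I$. On the other hand, a nilpotent ideal of
$\fq/\fq^\perp$ lies in $\Z_0/\Z_0^\perp$, so its orthogonal contains $\M/\M^\perp$. Hence
$\M=\M^\perp$. It follows that $\G$ contains the Lagrangian subspace $\N\oplus\M$ of $\E$,
and therefore $\G=\N\oplus\M\oplus(\G\cap\D'')$. \hfill\qed\medskip

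\begin{lemma}\label{lemma:complement}
$\G$ has a Lagrangian complement such that the projection $P:\D\to\G$ commutes with
$\ad(\M\oplus\Z)$ and preserves $\E$, $\D''$, $I$ and $I^\perp$.
\end{lemma}

{\em Proof.} The Lagrangian complements of $\M$ in $\fl$ form an affine space. As $\M$ is
semisimple, one of them, $\M^-$, is $\M$-stable. A complement of $I\cap\G''$ in $I$ is
isotropic and meets $\G''$ trivially, so it is contained in a Lagrangian complement
$\G''_-$ of $\G''$ in $\D''$. Take $\N^-\oplus\M^-\oplus\G''_-$. This space and $\G$ are
stable under $\M\oplus\Z$, which acts trivially on $\D''$. By construction, $P$ preserves
$\E$, $\D''$ and $I$. Its adjoint $1-P$ also preserves $I$, so $P$ preserves $I^\perp$.
\hfill\qed\medskip

\section{Vanishing of graph classes}\label{sec:vanishing}

This section contains the proof of Theorem \ref{thm:vanishing}. The theorem asserts the
solvability of a linear system, so we may assume that $\kk$ is algebraically closed. By
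(G3), $\gamma=d\beta$, where $\beta\in\dGC$ is a combination of connected graphs with
$2n\geq4$ vertices. By (\ref{chain}), $\gamma(\Theta)=\{\Theta,\beta(\Theta)\}$, where
$\beta(\Theta)\in\wedge^2(\D)$.

\subsection{A class in $H^2(\G,\kk)$}

\begin{lemma}\label{lemma:twist}
The restriction $\beta(\Theta)|_\G$ is a $2$-cocycle of the Lie algebra $\G$. Its
cohomology class does not change when $\Theta$ is twisted.
\end{lemma}

{\em Proof.} Let $f\in\wedge^2(\G)$ and $B=\kk[\tau,d\tau]$. For one choice of sign,
$X:=e^{\tau\{f,-\}}\Theta\pm f\,d\tau$ satisfies $dX+\frac12\{X,X\}=0$. Restriction to
$\G$ is the quotient of $\wedge(\D)\otimes B$ by the ideal $(\G)$ generated by $\G$. We
have $X\in(\G)$ and $X\equiv\mu$ mod $(\G)^2$. So $d+\{X,-\}$ induces on
$\wedge(\G^*)\otimes B$ the sum of $d$ and the Chevalley--Eilenberg differential.

Each graph of $\gamma$ has a vertex with no outgoing edge. The factors from $\G$ at this
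vertex are not contracted, so $\gamma(X)\in(\G)$. By (\ref{chain}), $\beta(X)|_\G$ is a
cocycle in $\wedge(\G^*)\otimes B$. Its values at $\tau=0$ and $\tau=1$ are therefore
cohomologous cocycles. \hfill\qed\medskip

\begin{prop}\label{prop:exact}
The cocycle $\beta(\Theta)|_\G$ is a coboundary.
\end{prop}

We first deduce Theorem \ref{thm:vanishing} from this. The proposition gives
$\eta\in\G^*$ such that $b:=\beta(\Theta)-\{\Theta,\eta\}$ vanishes on $\G$. This means
that $b\in(\G\otimes\G^*)\oplus\wedge^2(\G)$, and we have
$\gamma(\Theta)=\{\Theta,b\}$.

If $\Theta$ is a Lie bialgebra structure, we may also exchange $\G$ and $\G^*$. This
replaces $P$ by its adjoint, which amounts to reversing all edges. Reversal is an
automorphism of $\dGC$ preserving $\oGC$. So the proposition also gives $x\in\G$ such
that $\beta(\Theta)-\{\Theta,x\}$ vanishes on $\G^*$. As $\Theta$ vanishes on $\G$ and on
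$\G^*$, we have $\{\Theta,x\}|_\G=0$ and $\{\Theta,\eta\}|_{\G^*}=0$. Hence
$b:=\beta(\Theta)-\{\Theta,x+\eta\}$ lies in $\G\otimes\G^*$, as required.

To prove Proposition \ref{prop:exact}, we may assume by Lemma \ref{lemma:twist} that
$\G^*$ is the complement of Lemma \ref{lemma:complement}. Write
$\Theta=\Theta_\fs+\Theta'$, with $\Theta_\fs\in\wedge^3(\fs)$ and
$\Theta'\in\wedge^3(\D')$. Lemmas \ref{lemma:nilp} and \ref{lemma:ss} below show that
$\beta(\Theta)|_\G$ is then equal to zero.

\subsection{Elimination of $\Theta'$}

\begin{lemma}\label{lemma:nilp}
$\beta(\Theta)|_\G=\beta(\Theta_\fs)|_\G$.
\end{lemma}

{\em Proof.} Expand $\beta(\Theta)|_\G$ as a sum over connected trivalent graphs, whose
vertices carry $\Theta_\fs$ or $\Theta'$ and whose two free legs are paired with elements
of $\G$. Suppose that a nonzero term involves $\Theta'$. Let $\Gamma'$ be a connected
component of the subgraph spanned by the vertices carrying $\Theta'$. Say that $\Gamma'$
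has $j$ vertices, $e$ edges and $k\leq2$ free legs. Every other leg of $\Gamma'$ is joined
to a vertex carrying $\Theta_\fs$, so it is paired with a vector $Pw$ or $(1-P)w$, where
$w\in\fs$.

Filter $\D$ by $\D_{\geq-1}=\D$, $\D_{\geq0}=I^\perp$, $\D_{\geq1}=I$, $\D_{\geq2}=0$, and
give its tensor powers the product filtrations. The orthogonal of the part of degree
$\geq a$ is the part of degree $\geq1-a$. By Lemma \ref{lemma:ideal}, the form $\Theta'$
vanishes on $I^\perp\times I^\perp\times I^\perp$ and on $I\times I^\perp\times\D$. So the
tensor $\Theta'$ has degree $\geq1$. As $P$ preserves the filtration, contraction along
the edges of $\Gamma'$ gives a tensor of degree $\geq j$. This tensor is paired with $k$
vectors of degree $\geq-1$, and with other vectors of degree $\geq0$. Hence $j\leq k$.

In particular $j\leq2$, so $\Gamma'$ is not the whole graph, and at least one edge leaves
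it. Counting half-edges gives $3j\geq2e+k+1\geq2e+j+1$, so $e<j$. Thus $\Gamma'$ is a
tree with one or two vertices.

The form $\Theta'$ depends only on the $\D''$-components of its arguments, taken modulo
$\Z$, and on $\D''$ it equals $\la[-,-],-\ra$. The $\D''$-component of an element of $\G$
lies in $\G''$. If $w\in\fs$ has $\Z$-component $h$, then the $\D''$-components of $Pw$ and
$(1-P)w$ are $Ph$ and $h-Ph$, which are congruent to $\pm Ph\in\G''$ modulo $\Z$. The
contribution of $\Gamma'$ is therefore a combination of expressions
$$
\la[u_1,u_2],u_3\ra\qquad\text{or}\qquad\la P[u_1,u_2],[u_3,u_4]\ra,\qquad u_i\in\G''.
$$
These vanish, since $\G''$ is an isotropic subalgebra on which $P$ is the identity. This
contradicts the choice of the term. \hfill\qed\medskip

\subsection{The semisimple part}

\begin{lemma}\label{lemma:ss}
$\beta(\Theta_\fs)|_\G=0$.
\end{lemma}

{\em Proof.} The element $b:=\beta(\Theta_\fs)$ lies in $\wedge^2(\fs)$, since its factors
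are free legs of copies of $\Theta_\fs$. It is invariant under $\M\oplus\Z$, since
$\Theta_\fs$ and $P$ are. The $\Z$-invariant part of $\E$ is $\fl$, which is isomorphic to
$\M\oplus\M^*$ as an $\M$-module and so has no $\M$-invariants. Therefore $b=b_\E+b_\Z$,
with $b_\E\in\wedge^2(\E)$ invariant and $b_\Z\in\wedge^2(\Z)$.

Let $\Pi\subset\Z^*$ be the set of restrictions of the simple roots of $\fs$ which are not
roots of $\fl$ (for a Borel subalgebra contained in $\fp$). Then $\Pi$ is a basis of
$\Z^*$, and it consists of weights of $\Z$ in $\N$. Every weight in $\N$ is a nonzero
combination of $\Pi$ with coefficients $\geq0$.

It follows that an invariant alternating form on $\N\oplus\M$ is supported on $\M$. It is
then zero, as $\M$ is semisimple. So $b_\E|_\G=0$, and it remains to prove that $b_\Z=0$.

View $b$ as a skew endomorphism of $\fs$. Let $\alpha\in\Pi$. Choose $x\in\N$ and
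$x'\in\N^-$ of weights $\alpha$ and $-\alpha$ with $\la x,x'\ra=1$, and let $h\in\Z$
satisfy $\alpha(h)=0$. As $\{\Theta_\fs,\Theta_\fs\}=0$, (\ref{chain}) gives
$\gamma(\Theta_\fs)=\{\Theta_\fs,b\}$. So up to a nonzero factor,
$\gamma(\Theta_\fs)(x,x',h)$ equals
\begin{equation}\label{weight}
\Theta_\fs(bx,x',h)+\Theta_\fs(x,bx',h)+\Theta_\fs(x,x',bh)=\alpha(b_\Z h).
\end{equation}
The first two terms vanish because $[h,x]=[h,x']=0$.

We now compute $\gamma(\Theta_\fs)(x,x',h)$ from the graphs. Decompose $P$ according to
the weights of $\Z$ in $\G$. In each resulting term, every edge carries a combination of
$\Pi$ with coefficients $\geq0$. If the term is nonzero, then at each vertex the sums of
the incoming and of the outgoing weights agree modulo $\alpha$. For
$\alpha'\in\Pi\setminus\{\alpha\}$, the coefficients of $\alpha'$ thus form a nonnegative
circulation on the graph. The graphs of $\gamma$ have no directed cycle, so this
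circulation is zero. All weights are therefore multiples of $\alpha$. The vertex whose
free leg is paired with $h$ then contributes a factor $\la[h,u],u'\ra$, where the weight
of $u$ vanishes on $h$. So every term is zero.

By (\ref{weight}), $b_\Z$ preserves $\on{Ker}\alpha$. Being skew, it preserves the
orthogonal line $\kk h_\alpha$, where $h_\alpha\in\Z$ is dual to $\alpha$. The vector
$h_\alpha$ lies in one simple factor of $\fs$, and is proportional to a rational
combination of its coroots. So $\la h_\alpha,h_\alpha\ra\neq0$, and skewness gives
$b_\Z h_\alpha=0$. The $h_\alpha$ span $\Z$, so $b_\Z=0$. \hfill\qed\medskip

This proves Proposition \ref{prop:exact}, and with it Theorem \ref{thm:vanishing}.

\section{Comparison of associators}\label{sec:comparison}

We turn to Theorem \ref{thm:separation}. Let $\psi\neq0$ be the lowest term of
$\Phi'-\Phi$; it is a Lie polynomial of degree $n\geq3$. Set
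$R:=\kk[\hbar]/(\hbar^{n+1})$, and $X_R:=X\otimes R$ for any vector space $X$. In this
section, all quantizations are reduced modulo $\hbar^{n+1}$.

\subsection{The Etingof--Kazhdan tensor functor}

A Drinfeld--Yetter (DY) module over a Lie bialgebra $\G$ is a $\G$-module $X$ with a
coaction $\pi^*:X\to\G\otimes X$, such that
\begin{equation}\label{DY}
\pi^*(xv)=(\ad x\otimes1+1\otimes x)\pi^*(v)-\delta(x)(1\otimes v).
\end{equation}
If $\G$ is finite dimensional, with dual bases $(e_i)$ and $(e^i)$, this is a module over
the double, with $\pi^*(v)=\sum_ie_i\otimes e^iv$. The tensor
$t=\sum_i(e_i\otimes e^i+e^i\otimes e_i)$ acts on tensor products of DY modules by a
formula which makes sense in any dimension.

We use the following part of the construction of $Q_\Phi$ (\cite{EK1,EK2,EK6}; see also
\cite[Sections 2 and 6]{ATL}). For each DY module $X$, $Q_\Phi(\G)$ acts on $X_R$. This
action deforms that of $U(\G)$, and is trivial if $X$ is the trivial DY module. There are
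isomorphisms of $Q_\Phi(\G)$-modules $J_{X,Y}:X_R\otimes_RY_R\to(X\otimes Y)_R$, equal to
the identity modulo $\hbar$, such that
\begin{equation}\label{tensor}
\Phi(\hbar t^{12},\hbar t^{23})\,J_{X\otimes Y,Z}\,(J_{X,Y}\otimes1)
=J_{X,Y\otimes Z}\,(1\otimes J_{Y,Z}).
\end{equation}
The actions and the maps $J_{X,Y}$ are given by universal formulas in the bracket, the
cobracket, the actions and the coactions. They are therefore natural with respect to
morphisms of pairs $(\G,X)\to(\G',X')$, that is, pairs of linear maps commuting with
these four operations. They also respect gradings.

\subsection{The family $\cF$}

Let $\A=\GL_N$ and let $D\in\A$ be the identity matrix. Let $r_0$ be the standard
$r$-matrix of $\SL_N$, normalized so that $t_0:=r_0+r_0^{21}$ is dual to the trace form.
Choose non-isomorphic finite dimensional simple $\SL_N$-modules $V_1,V_2$, and a simple
submodule $W_0\subset V_1\otimes V_2$, all defined over $\QQ$. Then $t_0$ acts on $W_0$ by
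a rational scalar $-c$.

The element $r:=r_0+\frac c2D\otimes D$ makes $\A$ a quasitriangular Lie bialgebra. Every
$\A$-module becomes a DY module by $\pi^*(v)=r(1\otimes v)$, and $t$ then acts as
$t_0+cD\otimes D$. Let $D$ act by $1$ on $V:=V_1\oplus V_2$, and set
$$
W:=\{w-w^{21}\,|\,w\in W_0\}\subset\wedge^2V\subset V\otimes V.
$$
This is a submodule on which $t$ vanishes.

Let $\on{Lie}(V)$ be the free Lie algebra on $V$. For $v\in V$, set
$\delta(v):=\pi^*(v)^{21}-\pi^*(v)$. By (\ref{DY}), this extends the cobracket of $\A$ to
a cocycle on $\A\ltimes\on{Lie}(V)$. The co-Jacobi identity holds on $V$ because $\pi^*$
is a coaction, hence it holds everywhere. For $v,w\in V$, the cocycle identity gives
$$
\delta([v,w])=\pi^*([v,w])^{21}-\pi^*([v,w])+t(v\otimes w-w\otimes v).
$$
Viewing $W$ in the degree $2$ part of $\on{Lie}(V)$, we get $\delta(W)\subset\A\wedge W$.
So the ideal $(W)$ is a coideal, and
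$$
\G:=\A\ltimes\U,\qquad\text{where}\quad\U:=\on{Lie}(V)/(W),
$$
is a Lie bialgebra. It is graded by the eigenvalues of $\ad D$, and $\G_0=\A$,
$\G_1=V$. We let $\cF$ be the family of these Lie bialgebras, for all $N,V_1,V_2,W_0$.

\subsection{Quadratic relations of the quantization}

For $\G\in\cF$, the Hopf algebra $H:=Q_\Phi(\G)$ is graded, with $H_0=Q_\Phi(\A)$. The
left $H$-module $M:=H\otimes_{H_0}R$ is graded as well. Set
$$
\Rel(H):=(M_1\otimes M_1)\cap H_{>0}\cdot(M_{>0}\otimes M),
$$
where tensor products are over $R$ and $H$ acts through its coproduct.

\begin{lemma}\label{lemma:rel}
There is an isomorphism of $H_0$-modules $M_1\simeq V_R$, which takes $\Rel(H)$ to
$J_{V,V}^{-1}(W_R)$. Here $J_{V,V}$ is the map attached to $\A$.
\end{lemma}

{\em Proof.} The $\G$-module $U(\G)$ is a DY module, with $\pi^*(1)=0$ (\cite{EK1}). By
(\ref{DY}), it has a quotient DY module $L:=U(\G)/U(\G)\A\simeq U(\U)$, in which $L_{>0}$
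is a DY submodule. We have $L_0=\kk$, $L_1=V$ and $L_2=(V\otimes V)/W$. The inclusions
$(\A,\kk)\to(\G,L)$ and $(\A,V)\to(\G,L_{>0})$ are morphisms of pairs. By naturality,
$h\mapsto h\cdot1$ defines a graded map $M\to L_R$. It is bijective modulo $\hbar$ and
$L_R$ is free over $R$, so it is an isomorphism. In degree $1$, it gives $M_1\simeq V_R$.

For any DY module $X$ over $\G$, we have $H_{>0}\cdot X_R=(\U X)_R$. Indeed, $\U$ is an
ideal and a coideal, so $(\G,X)\to(\A,X/\U X)$ is a morphism of pairs by (\ref{DY}). This
gives the inclusion $\subset$. As $U(\G)_{>0}X=\U X$, equality follows by Nakayama's
lemma.

By naturality, $J_{L_{>0},L}$ restricts to $J_{V,V}$ on $V_R\otimes V_R$. So it takes
$\Rel(H)$ to $\big((V\otimes V)\cap\U\cdot(L_{>0}\otimes L)\big)_R$. The degree $2$ part of
$\U\cdot(L_{>0}\otimes L)$ consists of the elements
$\sum_i(v_iw_i\otimes1+w_i\otimes v_i)$ with $v_i,w_i\in V$. Such an element lies in
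$V\otimes V$ exactly when $\sum_iv_i\otimes w_i\in W$. The intersection is therefore $W$.
\hfill\qed\medskip

Let $\Delta_0$ be the usual coproduct of $U(\A)$, and let $d$ be the co-Hochschild
differential:
$$
dz=z\otimes1+1\otimes z-\Delta_0(z),\qquad dy=y^{2,3}-y^{12,3}+y^{1,23}-y^{1,2}.
$$
The cohomology of $(U(\A)^{\otimes\bullet},d)$ is $\wedge^\bullet(\A)$ (\cite{Dr:QH}). The
adjoint action is semisimple and $\wedge^2(\A)^\A=0$. So {\it every invariant $2$-cocycle
is of the form $dz$, with $z$ central}.

\begin{prop}\label{prop:y}
Let $\G\in\cF$. If $Q_\Phi(\G)$ and $Q_{\Phi'}(\G)$ are twist equivalent, then there is an
invariant $y\in U(\A)^{\otimes2}$ which preserves $W_0$ and satisfies
\begin{equation}\label{dy}
dy=\psi(t_0^{12},t_0^{23}).
\end{equation}
\end{prop}

{\em Proof.} We mark the objects attached to $\Phi'$ with a prime. Let $(i,T)$ be a twist
equivalence from $H$ to $H'$.

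We first make $(i,T)$ graded. For $u\in1+\hbar H'_{>0}$, we may replace it by
$(\Ad(u)\circ i,(u\otimes u)T\Delta'(u)^{-1})$. Suppose that the part of positive degree
of $i(D)$ is $\hbar^k\sum_{j>0}x_j$ modulo $\hbar^{k+1}$, with $x_j\in H'_j$. Taking
$u=1+\hbar^k\sum_jx_j/j$ removes this term. So we may assume that $i(D)\in H'_0$. Now $H_j$
and $H'_j$ are the generalized eigenspaces of $\ad D$ and $\ad i(D)$ for the eigenvalue
$j$, so $i$ is graded. The element $T$ is annihilated by the operator
$x\mapsto(i\otimes i)\Delta(D)\,x-x\,\Delta'(i(D))$ on $H'\otimes H'$. This operator
preserves the total degree $j$ and equals $j$ modulo $\hbar$. So $T\in H'_0\otimes H'_0$.

It follows that $i$ induces a graded isomorphism $v:M\to M'$. The map
$T^{-1}(v\otimes v)$ intertwines the actions of $H$ on $M\otimes M$ and of $H'$ on
$M'\otimes M'$, and preserves the degree of each factor. So it takes $\Rel(H)$ to
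$\Rel(H')$.

The action of $H_0$ on $U(\A)_R$ commutes with right multiplications, by naturality. It
therefore identifies $H_0$ with $U(\A)_R$ as an algebra, compatibly with the actions on
$X_R$ for all $\A$-modules $X$. In the same way, $J_{X,Y}$ is the action of an element
$J\in U(\A)_R^{\otimes2}$. By (\ref{tensor}), the twist of $H_0$ by $J$ is
$$
A_\Phi:=\big(U(\A)_R,\Delta_0,\Phi(\hbar t_0^{12},\hbar t_0^{23})\big).
$$
The central term $cD\otimes D$ drops out here because $\log\Phi$ is a Lie series without
linear part. Let $\sigma$ be the automorphism of $U(\A)_R$ induced by $i$, and set
$G:=J'T^{-1}\sigma^{\otimes2}(J)^{-1}$. Then $A_{\Phi'}$ is the twist of $\sigma(A_\Phi)$
by $G$. The map $v:V_R\to V_R$ is $\sigma$-linear, and by Lemma \ref{lemma:rel},
$G(v\otimes v)W_R=W_R$.

These properties persist if we replace $(\sigma,v,G)$ by
$(\Ad(u)\circ\sigma,uv,\Delta_0(u)G(u\otimes u)^{-1})$, where $u\equiv1$ mod $\hbar$. As
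$H^1(\SL_N,U(\A))=0$, we can arrange in this way that $\sigma$ is the identity on
$\SL_N$. Then $v$ is a scalar on $V_1$ and on $V_2$, so $GW_R=W_R$. Moreover, $G$ commutes
with $\Delta_0(\SL_N)$, so it is invariant. The coproduct of $\sigma(A_\Phi)$ is thus
$G^{-1}\Delta_0G=\Delta_0$, and its associator is that of $A_\Phi$. Hence
\begin{equation}\label{G}
\Phi'(\hbar t_0^{12},\hbar t_0^{23})\,G^{1,2}G^{12,3}
=G^{2,3}G^{1,23}\,\Phi(\hbar t_0^{12},\hbar t_0^{23}).
\end{equation}

Suppose that $G\equiv1+\hbar^ky$ mod $\hbar^{k+1}$, with $k<n$. Then (\ref{G}) gives
$dy=0$, so $y=dz$ with $z$ central. Multiply $G$ by $\Delta_0(u)(u\otimes u)^{-1}$, where
$u=1+\hbar^kz$. This removes the term $\hbar^ky$. It preserves (\ref{G}) and invariance.
It also preserves the equality $GW_R=W_R$, since $u$ is a scalar on $V_1$ and on $V_2$. We
thus reach $G=1+\hbar^ny$. Then (\ref{G}) becomes (\ref{dy}), and $y$ preserves $W$, hence
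also its projection $W_0$. \hfill\qed\medskip

\subsection{Proof of Theorem \ref{thm:separation}}

Take $N=3n+2$, and suppose that $Q_\Phi(\G)$ and $Q_{\Phi'}(\G)$ are twist equivalent for
all choices of $V_1,V_2,W_0$. Equation (\ref{dy}) does not involve these choices. Two of
its invariant solutions differ by an element $dz$ with $z$ central, which preserves every
$W_0$. So by Proposition \ref{prop:y}, invariant solutions exist, and each of them
preserves every $W_0$.

We fix a convenient solution $y$. Applying the projection $\GL_N\to\SL_N$, we may take
$y\in U(\SL_N)^{\otimes2}$. Symmetrization is an equivariant isomorphism of coalgebras
$S(\SL_N)\to U(\SL_N)$, so it gives a grading preserved by $d$. The right side of
(\ref{dy}) has total PBW degree $\leq n+1$, so we may assume the same of $y$.

On each multiplicity space of $V_1\otimes V_2$, $y$ preserves all rational lines, so it
acts by a scalar. Let $y'\in U(\SL_N)^{\otimes2}$ be invariant. Then $[y,y']$ acts by zero
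on $V_1\otimes V_2$ whenever $V_1\not\simeq V_2$. If $\Omega$ is the Casimir element,
$(\Omega\otimes1-1\otimes\Omega)[y,y']$ thus acts by zero on all finite dimensional simple
modules over $\SL_N\oplus\SL_N$. These modules separate the elements of the enveloping
algebra, which is a domain. So $[y,y']=0$. As $D$ is central, $y$ commutes with all
invariants of $U(\GL_N)^{\otimes2}$. Proposition \ref{prop:app} now gives $\psi=0$, a
contradiction. \hfill\qed\medskip

\appendix
\section{Invariants of pairs of matrices}\label{app}

\begin{prop}\label{prop:app}
Let $\psi$ be a homogeneous Lie polynomial of degree $n\geq2$ in two variables, and let
$N=3n+2$. Let $y\in U(\GL_N)^{\otimes2}$ be an invariant element of PBW degree $\leq n+1$,
which commutes with all invariant elements. If $dy=\psi(t_0^{12},t_0^{23})$, then
$\psi=0$.
\end{prop}

The last step of the proof tests cyclic words against high powers of the generators, a
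device also used in \cite{AKKN}.\medskip

{\em Proof.} Using the trace form, we view symbols of elements of $U(\GL_N)^{\otimes k}$
as polynomial functions of $k$ matrices. Their Poisson bracket is
$\{f,g\}=\sum_i\on{tr}(X_i[\nabla_if,\nabla_ig])$, where $\nabla_i$ is the gradient in
$X_i$. We may replace $t_0$ by the tensor dual to the trace form of $\GL_N$, as the
difference is central. The symbol of degree $n+1$ of $\psi(t_0^{12},t_0^{23})$ is then
$\psi(\on{tr}X_1X_2,\on{tr}X_2X_3)$, computed with Poisson brackets. By induction on Lie
monomials, it equals $\on{tr}(X_2\psi(X_1,X_3))$ up to terms of degree $\geq2$ in $X_2$.

Let $f(X,Y)$ be the symbol of degree $n+1$ of $y$. That of $dy$ is
$$
f(X_2,X_3)-f(X_1+X_2,X_3)+f(X_1,X_2+X_3)-f(X_1,X_2).
$$
Comparing the terms linear in $X_2$, we get
\begin{equation}\label{grad}
\psi(X,Y)=(\nabla_2f-\nabla_1f)(X,Y)+\nabla_1f(0,Y)-\nabla_2f(X,0).
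\end{equation}

Set $a:=n+1$ and $g:=\on{tr}(X^aY^a)$. This is the symbol of an invariant element, so
$\{f,g\}=0$. We have $[\nabla_2g,Y]=-[\nabla_1g,X]=[X^a,Y^a]$, so
$\nabla_2f-\nabla_1f$ is orthogonal to $[X^a,Y^a]$. By invariance of $f$, the last two
terms of (\ref{grad}) commute with $Y$ and with $X$ respectively, so they are also
orthogonal to $[X^a,Y^a]$. Therefore
\begin{equation}\label{traces}
\on{tr}(\psi(X,Y)X^aY^a)=\on{tr}(\psi(X,Y)Y^aX^a).
\end{equation}

The traces of distinct cyclic words of length $N$ are linearly independent. Indeed, given
a word $u_1\cdots u_N$, substitute for each letter the sum of the matrix units
$E_{i,i+1}$, $i\in{\mathbb Z}/N$, over the positions $i$ where it occurs. Among words of
length $N$, exactly the rotations of $u_1\cdots u_N$ then have nonzero trace. So
(\ref{traces}) is an identity of cyclic words.

Let $w,w'$ be words of length $n$. The cyclic word $wX^aY^a$ has exactly one maximal run
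of $X$'s of length $\geq a$, and one such run of $Y$'s. So it contains $X^aY^a$ only once,
and it determines $w$. In the same way, $w'Y^aX^a$ determines $w'$. If these two cyclic
words are equal, then each long run is immediately followed by the other, so
$w=Y^iX^{n-i}$ and $w'=X^{n-i}Y^i$ for some $i$. Hence (\ref{traces}) forces
$$
\psi=\sum_ic_i(Y^iX^{n-i}+X^{n-i}Y^i),\qquad c_i\in\kk.
$$
A Lie polynomial of degree $\geq2$ vanishes on commuting variables, so all the $c_i$ are
zero. \hfill\qed\medskip

\end{document}
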